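\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Syz}{Syz}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
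\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}

\title[Hyperplane sections, traces and Cohen-Macaulay type]{General hyperplane sections, canonical traces and finite Cohen-Macaulay type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a complete equicharacteristic Cohen-Macaulay local ring with algebraically closed residue field is a hypersurface if it has finite Cohen-Macaulay type and dimension at least four. Thus, in these dimensions, the only singularities of finite Cohen-Macaulay type are the simple ones. When the residue field is uncountable, we prove the same for countable Cohen-Macaulay type in dimension at least five. No grading is assumed, and the characteristic is arbitrary.
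\end{abstract}

\section{Introduction}

\subsection{Finite Cohen-Macaulay type (Section \ref{sec-four})}

A CM (Cohen-Macaulay) local ring is \emph{of finite CM type} if it has only finitely many indecomposable maximal CM modules up to isomorphism. The books \cite{Yos} and \cite{LW} are accounts of the subject. The Gorenstein case was settled in the last century. Such a ring is a hypersurface by Herzog \cite{Her}, and the hypersurfaces which occur are the regular ones and the simple singularities \cite{BGS,Kno,GK}. Among non-Gorenstein rings of dimension greater than two, the known examples are due to Auslander and Reiten:

\begin{ex}[\cite{AR}]
The rings
\[
\mathbb{C}[[x^2,xy,xz,y^2,yz,z^2]] \quad\text{and}\quad \mathbb{C}[[x,y,z,u,v]]/(xz-y^2,\,xv-yu,\,yv-zu)
\]
are of finite CM type and are not Gorenstein.
\end{ex}

Both have dimension three, and no further example has appeared since (see \cite{KT} for a recent account). This leaves the following long-standing problem:

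\begin{prob}\label{prob-main}
Is every CM local ring of finite CM type and of dimension $\ge 4$ a hypersurface?
\end{prob}

The answer is known to be positive for scrolls and quotient singularities \cite{AR}, and for standard graded rings by Eisenbud and Herzog \cite{EH}. These results depend on a grading or a group action. We will solve the problem without such a structure:

\begin{thm}[Theorem \ref{thm-finite}]
Let $R$ be a complete CM local ring which contains a field and has algebraically closed residue field. If $R$ is of finite CM type and $\dim R\ge 4$, then $R$ is a hypersurface. Hence it is regular or a simple singularity.
\end{thm}

Corollary \ref{cor-excellent} extends the first assertion to excellent rings with perfect residue field. We do not treat dimension three or mixed characteristic.

\subsection{Countable Cohen-Macaulay type (Section \ref{sec-five})}

The same question arises for rings with countably many indecomposable maximal CM modules; see \cite{Sch,HL} and, for the graded case, \cite{Sto}. In dimension $\ge5$, our proof uses only the cardinality of the set of these modules.

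\begin{thm}[Theorem \ref{thm-five}]
Let $R$ be a complete CM local ring which contains a field and has uncountable algebraically closed residue field. If $R$ is of countable CM type and $\dim R\ge5$, then $R$ is a hypersurface.
\end{thm}

In characteristic $\ne2$, it follows from \cite{BGS} that such a ring is regular, simple, or of type $A_\infty$ or $D_\infty$.

\subsection{General hyperplane sections (Sections \ref{sec-section} to \ref{sec-cone})}

Our first step resembles an argument of Yasuda \cite[Section 2]{Yas}, which builds on Leuschke's \cite{Leu}. Yasuda considers a pure finite extension $R\subset S$ and an additive generator $M$ of the maximal CM $S$-modules. He moves a complex across the extension by $\Hom_R(S,-)$ and sees from the depth lemma that a high syzygy lies in $\add(M)$. Then he returns to $R$ by means of the splitting.

We consider the finite map $R\to R/xR$, with $M$ now a generator over $R$ and with $\Ext^1_R(R/xR,-)$ in place of $\Hom_R(S,-)$. High $R$-syzygies of $R/xR$-modules lie in $\add(M)$. There is no splitting, and its role is played by the choice of $x$. Only finitely many ideals annihilate the stable endomorphism rings of the summands of $M$, and a general $x$ avoids all those which do not contain the maximal ideal $\fm$. So $\fm$ acts as zero wherever $x$ does (Proposition \ref{prop-key}). Related uses of syzygies and annihilators are found in \cite{EH} and \cite{HL}.

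We draw three consequences:
\begin{enumerate}
\item $R/xR$ is nearly Gorenstein in the sense of \cite{HHS} (Corollary \ref{cor-trace}).
\item $R$ has minimal multiplicity (Theorem \ref{thm-minmult}). For finite type this is a conjecture of Eisenbud and Herzog; see \cite[Conjecture 7.21]{LW}.
\item The equations of $R$ cannot be too singular at a point of the tangent cone lying on $x=0$ (Proposition \ref{prop-jet}).
\end{enumerate}
If $R$ is not Gorenstein, then (1) and (2) produce a base point free system of quadrics on the projectivized tangent cone of $R/xR$. With (3), we will show that it cannot exist in dimension $\ge5$. Dimension four needs one more input, from Auslander-Reiten theory.

\subsection{Convention}

We fix an algebraically closed field $k$. Except in Corollary \ref{cor-excellent}, $(R,\fm)$ is a complete Noetherian CM local $k$-algebra with residue field $k$, dimension $d\ge2$ and canonical module $\omega$. Modules are finitely generated, and a \emph{CM module} is a maximal CM module. The $i$-th syzygy of $N$ is written $\Syz^iN$.

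We fix a $k$-subspace $V\subset\fm$ which maps isomorphically onto $\fm/\fm^2$. Then $R=Q/J$, where $Q$ is the power series ring on a basis of $V$. We put $c:=\dim V-d$, so that $R$ is a hypersurface exactly when $c\le1$. The part of degree $j$ of $f\in Q$ is written $f^{[j]}$. Projective bundles and Grassmannians parametrize quotients.

\section{Modules over a general hyperplane section}\label{sec-section}

\subsection{Preliminaries}

\begin{defn}
We say that $R$ \emph{has few CM modules} if the set of isomorphism classes of indecomposable CM $R$-modules has cardinality less than that of $k$.
\end{defn}

This holds if $R$ is of finite CM type. It also holds if $R$ is of countable CM type and $k$ is uncountable.

\begin{defn}
Let $L$ be a module over a local ring $S$. We denote by $\fa_S(L)$ the ideal of those $r\in S$ for which $r\cdot\mathrm{id}_L$ factors through a free module. The \emph{trace} $\tr_S(L)$ is the sum of the images of all maps $L\to S$.
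\end{defn}

The ideal $\fa_S(L)$ is the annihilator of the functor $\Ext^1_S(L,-)$. It is also the annihilator of the single extension $0\to\Syz^1L\to F\to L\to0$ with $F$ free. It kills $\Tor_i^S(L,-)$ for $i>0$, and $\fa_S(L\oplus L')=\fa_S(L)\cap\fa_S(L')$.

If $L$ is an ideal containing a nonzerodivisor, then
\begin{equation}\label{eq-trace}
\fa_S(L)\subset\tr_S(L)
\end{equation}
(compare \cite{DKT}). Indeed, suppose $rw=\sum f_j(w)w_j$ for all $w\in L$, with $f_j:L\to S$ and $w_j\in L$. Each $f_j$ is multiplication by a fraction, so $r=\sum f_j(w_j)$.

\subsection{Admissible elements}

\begin{defn}
A nonzero element $x\in V$ is \emph{admissible} if $x\notin\fa_R(L)+\fm^2$ for every indecomposable CM module $L$ with $\fm\not\subset\fa_R(L)$.
\end{defn}

\begin{lem}\label{lem-exist}
If $R$ has few CM modules, then every nonempty Zariski open subset of $V$ contains an admissible element.
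\end{lem}

\begin{proof}
By Nakayama's lemma, each $L$ in the definition excludes a proper subspace of $V$. An affine space over $k$ is not a union of fewer than $\sharp k$ proper closed subsets.
\end{proof}

\begin{prop}\label{prop-key}
Let $x$ be admissible and $N$ an $R$-module with $xN=0$. If $\Syz^iN$ is CM, then $\fm\subset\fa_R(\Syz^iN)$. In particular, this holds for $i=d$.
\end{prop}

\begin{proof}
The element $x$ kills $\Ext_R^{i+1}(N,-)=\Ext^1_R(\Syz^iN,-)$. Hence $x\in\fa_R(L)$ for every indecomposable summand $L$ of $\Syz^iN$. By admissibility, $\fm\subset\fa_R(L)$ for each of them. The last assertion follows from the depth lemma.
\end{proof}

\begin{cor}\label{cor-regular}
Let $x$ be admissible. Then $R_\fp$ is regular for every prime $\fp\ne\fm$ containing $x$. Moreover $R$ is reduced.
\end{cor}

\begin{proof}
By the proposition, $\Syz^d(R/\fp)$ is free at $\fp$. So the residue field of $R_\fp$ has finite projective dimension. It follows that the singular locus has dimension $\le1$. Since $R$ is CM and $d\ge2$, it is reduced.
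\end{proof}

\begin{cor}\label{cor-trace}
Let $x$ be an admissible nonzerodivisor and $(R',\fm'):=(R/xR,\fm/xR)$. Then $\fm'\subset\fa_{R'}(L/xL)$ for every CM $R$-module $L$. In particular, the canonical module $\omega':=\omega/x\omega$ of $R'$ satisfies $\fm'\subset\tr_{R'}(\omega')$.
\end{cor}

\begin{proof}
Let $N$ be a CM $R'$-module. Put $N^\dagger:=\Hom_{R'}(N,\omega')$ and $L^\vee:=\Hom_R(L,\omega)$. Canonical duality over $R'$ and change of rings give
\begin{align*}
\Ext^1_{R'}(L/xL,N)&\cong\Ext^1_{R'}(N^\dagger,L^\vee/xL^\vee)\\
&\cong\Ext^2_R(N^\dagger,L^\vee)\cong\Ext^1_R(\Syz^1_RN^\dagger,L^\vee).
\end{align*}
As $\Syz_R^1N^\dagger$ is CM, Proposition \ref{prop-key} shows that $\fm$ kills these modules. Taking $N=\Syz^1_{R'}(L/xL)$, we get the first assertion.

By Corollary \ref{cor-regular}, $R'$ is generically Gorenstein. So $\omega'$ is isomorphic to an ideal containing a nonzerodivisor, and \eqref{eq-trace} applies.
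\end{proof}

\section{Minimal multiplicity}\label{sec-minmult}

\begin{thm}\label{thm-minmult}
If $R$ has few CM modules, then $\fm^2=(x_1,\dots,x_d)\fm$ for some system of parameters $x_1,\dots,x_d\in V$.
\end{thm}

\begin{proof}
We will cut $R$ down to a curve and bound the conductor of that curve. We first choose the curve.

\begin{claim}\label{claim-curve}
There is a system of parameters $x_1,\dots,x_{d-1},t\in V$ with $x_1$ admissible which has the following properties. The ring $C:=R/(x_1,\dots,x_{d-1})$ is reduced. If $O$ is the normalization of a branch of $C$, then $\fm O=tO$, and there are derivations $\partial_1,\dots,\partial_{d-1}:R\to O$ with $\partial_i(x_j)=\delta_{ij}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-curve}]
Let $U\subset\Spec R\setminus\{\fm\}$ be the regular locus. It is dense by Corollary \ref{cor-regular}. Let $\Omega$ be the module of continuous differentials of $R/k$, which is a quotient of $V\otimes R$. By the Jacobian criterion \cite[Theorem 30.10]{Mat}, it is locally free of rank $d$ on $U$.

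The quotients $V\otimes\cO_U\to\fm\cO_U=\cO_U$ and $V\otimes\cO_U\to\Omega|_U$ embed $U$ into $\Spec R\times\PP(V)\times\mathrm{Gr}(V,d)$. Let $X$ be the closure of $U$. It carries quotient bundles $\cM\cong\fm\cO_X$ and $\cN$ of $V\otimes\cO_X$, of ranks $1$ and $d$. Its closed fiber $E$ has dimension $\le d-1$.

For a closed point $q\in E$, let $V_q$ be the hyperplane $\ker(V\to\cM(q))$. Its image in $\cN(q)$ has dimension $\ge d-1$. So the tuples in $V_q^{d-1}$ which become linearly dependent in $\cN(q)$ form a subset of codimension $\ge d$ in $V^{d-1}$. Also $V_q^d$ has codimension $d$ in $V^d$. Since $\dim E\le d-1$, a general tuple $(x_1,\dots,x_{d-1},t)$ satisfies the following condition:
\begin{quote}
if $q\in E$ and $x_1,\dots,x_{d-1}\in V_q$, then $t\notin V_q$ and $x_1,\dots,x_{d-1}$ are linearly independent in $\cN(q)$.
\end{quote}
Such a tuple generates $\fm\cO_X$, so it is a system of parameters. By Lemma \ref{lem-exist}, we can take $x_1$ admissible.

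Let $\fp\subset R$ correspond to a minimal prime of $C$ and let $O$ be the normalization of $R/\fp$. By Corollary \ref{cor-regular}, $\fp\in U$. Hence $\Spec O\to\Spec R$ lifts to $X$; let $q\in E$ be the image of the closed point. The bundles $\cM$ and $\cN$ pull back to $\fm O$ and $(\Omega\otimes O)/\mathrm{torsion}$.

The $x_i$ vanish in $O$, so they lie in $V_q$. Therefore $\fm O=tO$, and $dx_1,\dots,dx_{d-1}$ are part of a basis of $(\Omega\otimes O)/\mathrm{torsion}$. The dual basis gives the $\partial_i$. These derivations show that the $x_i$ are linearly independent in $\fp R_\fp/\fp^2R_\fp$. As $R_\fp$ is regular of dimension $d-1$, the ring $C_\fp$ is a field. So the CM ring $C$ is reduced.
\end{proof}

Fix a branch $O$ and let $\pi:C\to O$ be the natural map. The Koszul complex identifies $\Ext^{d-1}_R(C,N)$ with $N/(x_1,\dots,x_{d-1})N$, naturally in $N$. It also identifies $\Ext^*_R(C,C)$ with the exterior algebra on classes $\eta_i$ dual to the $x_i$.

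Let $\theta_i\in\Ext^1_R(O,O)$ be the class of $O[\epsilon]/(\epsilon^2)$, on which $r\in R$ acts as $r+\partial_i(r)\epsilon$. Since $\partial_i(x_j)=\delta_{ij}$, we have $\theta_i\pi=\pm\pi\eta_i$. Hence the Yoneda product $\theta:=\theta_1\cdots\theta_{d-1}$ satisfies
\[
\theta\pi=\pm\pi\eta_1\cdots\eta_{d-1}=\pm1\in O=\Ext^{d-1}_R(C,O).
\]

The module $L:=\Syz_R^{d-1}O$ is CM. By Proposition \ref{prop-key}, there are $f_j:L\to R$ and $l_j\in L$ with $t\cdot\mathrm{id}_L=\sum f_j(-)l_j$. Represent $\theta$ by a map $L\to O$. Then $t\theta=\sum\theta(l_j)f_j$, where $f_j$ is regarded as a class in $\Ext_R^{d-1}(O,R)$. Composing with $\pi$, we obtain
\[
\pm t=\sum_j\theta(l_j)\cdot(f_j\pi)\quad\text{in }O,\qquad f_j\pi\in\Ext^{d-1}_R(C,R)=C.
\]
On $C$-modules, the functor $\Ext^{d-1}_R(-,R)$ is isomorphic to $\Hom_C(-,C)$. So each $f_j\pi$ is the value at $1$ of a $C$-linear map $O\to C$. Since $O$ is a discrete valuation ring, there is such a map $g$ for which the image of $g(1)$ in $O$ divides $t$.

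Regard $O$ as a direct factor of the normalization $\bar C$ of $C$. Then $g$ is multiplication by $g(1)$, which lies in this factor. Therefore $tO\subset g(O)\subset C$. This holds for every branch, so $t\bar C\subset C$.

Now $\fm C\subset\fm\bar C=t\bar C\subset\fm C$. Hence $\fm C=t\bar C$ and $\fm^2C=t\fm C$. It follows that $\fm^2\subset(x_1,\dots,x_{d-1},t)$. These elements are linearly independent modulo $\fm^2$, and the theorem follows with $x_d=t$.
\end{proof}

\section{A constraint on the tangent cone}\label{sec-cone}

From now on we suppose that $R$ has few CM modules. By Theorem \ref{thm-minmult} and Sally's theorem \cite{Sal}, the graded ring $G:=\gr_\fm R$ is CM with Hilbert series $(1+cs)/(1-s)^d$. Modulo any linear system of parameters it becomes $k[z_1,\dots,z_c]/(z_1,\dots,z_c)^2$. So $R$ is Gorenstein if and only if $c\le1$, and the ideal $J^*$ of initial forms of $J$ is generated by quadrics. Let $Z:=\Proj G\subset\PP:=\PP(V)$ and let $\cI$ be its ideal sheaf.

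Take a basis $q_1,\dots,q_r$ of $J^*_2$ and elements $f_i\in J$ with $f_i^{[2]}=q_i$. The $f_i$ generate $J$. If $\sum s_iq_i=0$ for forms $s_i$ of equal degree, then $\sum s_if_i^{[3]}$ is zero or the initial form of $\sum s_if_i\in J$. Hence $q_i\mapsto f_i^{[3]}$ defines a homomorphism $J^*\to G$ of degree one. It does not depend on the choices. We thus have two maps,
\[
\delta:\cI\to\Omega_\PP|_Z\quad\text{and}\quad\gamma:\cI\to\cO_Z(1),
\]
of which the first is differentiation.

The next result extends to arbitrary codimension an idea of Buchweitz, Greuel and Schreyer \cite{BGS}, who consider the ideals $I$ whose square contains the equation of a hypersurface.

\begin{prop}\label{prop-jet}
Let $x$ be admissible and let $p\in Z$ be a closed point on the hyperplane $x=0$. Then no nonzero vector in $\cI\otimes k(p)$ is killed by both $\delta$ and $\gamma$.
\end{prop}

\begin{proof}
Suppose that there is such a vector. We may assume that it is represented by $q_1$. Choose a basis $t,u_2,\dots,u_m$ of $V$ such that the $u_i$ vanish at $p$. Let $I\subset Q$ be the ideal generated by the regular sequence $(h_1,\dots,h_m):=(t^2,u_2,\dots,u_m)$. Then $N:=Q/I=k[t]/(t^2)$ is an $R$-module killed by $x$.

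The condition on $\delta$ says that $q_1\in(u_2,\dots,u_m)^2$. The condition on $\gamma$ says that $f_1^{[3]}$ vanishes at $p$. Since $I^2$ contains all forms of degree $\ge4$, we get
\[
f_1\in I^2.
\]

Choose a linear function $\lambda$ on $J_2^*$ which factors through $\cI(2)\otimes k(p)$ and has $\lambda(q_1)=1$. We claim that $f_i\mapsto\lambda(q_i)$ defines a $Q$-linear map $\chi:J\to N$. Suppose $\sum s_if_i=0$. Looking at degrees two and three, we find $s_i^{[0]}=0$ and $\sum s_i^{[1]}q_i=0$. Let $\sigma_i$ be the coefficient of $t$ in $s_i^{[1]}$. Then $\sum\sigma_iq_i$ is zero in $\cI(2)\otimes k(p)$, and $s_i\equiv\sigma_it$ modulo $I$. So $\sum s_i\lambda(q_i)=0$ in $N$, as claimed.

We now build a Tate resolution $(\cT,\partial)$ of $N$ over $R$, with divided powers (see \cite[Chapter 1]{GL}). Start from the Koszul complex $K=R\langle e_1,\dots,e_m\rangle$ with $\partial e_i=h_i$. We have $H_1(K)=\Tor_1^Q(R,N)=J/IJ$, where $\sum g_ih_i\in J$ corresponds to the cycle $\sum g_ie_i$. Adjoin variables $T_1,\dots,T_r$ of degree two such that $\partial T_i$ represents $f_i$. Since $f_1\in I^2$, we can take $\partial T_1\in IK$. Then adjoin variables of degree $\ge3$ to kill the remaining homology.

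Define an $R$-linear derivation $\vartheta$ of degree $-2$ on $K\langle T_1,\dots,T_r\rangle$ by
\[
\vartheta(K)=0,\qquad\vartheta(T_i^{(j)})=\lambda(q_i)T_i^{(j-1)}.
\]
It commutes with $\partial$. It extends to a further variable $T$, with the same property, provided that the cycle $\vartheta(\partial T)$ is a boundary. This is automatic if $\deg T>3$. If $\deg T=3$, write $\partial T=\sum r_iT_i+\kappa$ with $\kappa\in K_2$. Then $\sum r_if_i=0$ in $J/IJ$. Applying $\chi$, we see that $\vartheta(\partial T)=\sum r_i\lambda(q_i)$ lies in $IR=\partial K_1$. So $\vartheta$ extends to $\cT$.

For every $j$, the element $T_1^{(j)}\otimes1$ is a cycle of $\cT\otimes_RN$, and $\vartheta^j(T_1^{(j)})=1$. Therefore $\vartheta^j$ induces a surjection $\Tor^R_{2j}(N,N)\to N$. In particular $t\Tor_{2j}^R(N,N)\ne0$. For $2j>d$, this contradicts Proposition \ref{prop-key}.
\end{proof}

\section{Dimension at least five}\label{sec-five}

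\subsection{A system of quadrics}\label{subsec-quadrics}

Until Theorem \ref{thm-five}, we suppose that $R$ has few CM modules, $d\ge4$ and $c\ge2$. By Lemma \ref{lem-exist} and Bertini's theorem, there is an admissible $x$ with two further properties:
\begin{enumerate}
\item $x$ is part of a linear system of parameters of $G$;
\item $Y:=Z\cap\{x=0\}$ is smooth at each of its points where $Z$ is smooth.
\end{enumerate}
Define $R'$, $\fm'$ and $\omega'$ as in Corollary \ref{cor-trace}. Then $G':=G/xG=\gr_{\fm'}R'$, and $Y=\Proj G'$ is a connected CM scheme of dimension
\[
n:=d-2\ge2
\]
and degree $c+1$ in the hyperplane $\PP'\cong\PP^{n+c}$ of $\PP$. We put $\cH:=\cO_Y(1)$ and $W:=\gr_{\fm'}\omega'$.

\begin{lem}\label{lem-bundles}
The module $W$ is the shifted canonical module $\omega_{G'}(n)$ and has Hilbert series $(c+s)/(1-s)^{n+1}$. The associated sheaf $\cL=\omega_Y\otimes\cH^n$ is invertible. Both $\cL$ and $\cA:=\cH\otimes\cL^{-1}$ are globally generated.
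\end{lem}

\begin{proof}
Let $(P,\fn)$ be the power series ring on a linear system of parameters of $G'$. Then $R'$ has a $P$-basis $1,z_1,\dots,z_c$ with $z_iz_j\in\fn^2+\sum_l\fn z_l$. Let $1^*,z_1^*,\dots,z_c^*$ be the dual basis of $\omega'=\Hom_P(R',P)$. We have
\[
z_iz_l^*\in\delta_{il}1^*+\sum_j\fn z_j^*,\qquad z_i1^*\in\sum_j\fn^2z_j^*.
\]
Hence $\fm'^j\omega'=\fn^{j-1}1^*\oplus\bigoplus_l\fn^jz_l^*$ for $j\ge1$. So $W$ is the dual of $G'$ over $\gr P$, shifted so as to be generated by $W_0$. This proves the first assertion.

Since $R'$ is not Gorenstein, every map $\omega'\to R'$ has image in $\fm'$. It therefore induces a map $W\to G'$ of degree one, which we call its \emph{linear part}. The linear parts form a subspace $F_0$ of $F:=\Hom_{G'}(W,G')_1$. Corollary \ref{cor-trace} gives
\begin{equation}\label{eq-span}
F_0\cdot W_0=G'_1.
\end{equation}
Thus $F_0\otimes\cL\to\cH$ is surjective. The stalks of $\cL$ are canonical modules, hence indecomposable. So they are free, and $F_0$ generates $\cA$.
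\end{proof}

Since $G'$ has depth $\ge2$, we have $F=H^0(Y,\cA)$.

\begin{lem}\label{lem-quadric}
The zero scheme $D$ of a general $\varphi\in F$ is a quadric hypersurface in the linear subspace $\PP^n\subset\PP'$ defined by $\varphi(W_0)$.
\end{lem}

\begin{proof}
The section $\varphi$ vanishes on no component of $Y$. So $\varphi:W(-1)\to G'$ is injective, and its cokernel has Hilbert series
\[
\frac{1+cs-s(c+s)}{(1-s)^{n+1}}=\frac{1-s^2}{(1-s)^{n+1}}.
\]
This cokernel is thus a quotient of a polynomial ring in $n+1$ variables modulo one quadric. The two rings have the same Hilbert series, so they are equal.
\end{proof}

It follows that $(\cA\cdot\cH^{n-1})=2$ and $(\cL\cdot\cH^{n-1})=c-1>0$. Put
\[
\beta:=(\cA^2\cdot\cH^{n-2}),\qquad\text{so that}\qquad(\cA\cdot\cL\cdot\cH^{n-2})=2-\beta.
\]
These two numbers are the degrees of $\cA$ and $\cL$ on $D$. Hence $\beta\in\{0,1,2\}$.

We will use three standard facts, in which components carry the reduced structure.
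\begin{itemize}
\item On a component of $Y$, nef classes $B_1,\dots,B_n$ satisfy the Hodge inequality $(B_1B_2B_3\cdots B_n)^2\ge(B_1^2B_3\cdots B_n)(B_2^2B_3\cdots B_n)$ \cite[\S1.6]{Laz}.
\item A globally generated line bundle of degree zero on a component is trivial there.
\item A connected CM scheme remains connected when a closed subset of codimension $\ge2$ is removed \cite{Har}.
\end{itemize}

\begin{lem}\label{lem-beta2}
We have $\beta\ne2$.
\end{lem}

\begin{proof}
Suppose $\beta=2$. Then $(\cA\cdot\cL\cdot\cH^{n-2})=0$ on every component of $Y$. By the Hodge inequality, one of $(\cA^2\cdot\cH^{n-2})$ and $(\cL^2\cdot\cH^{n-2})$ also vanishes on that component. So one of $\cA$ and $\cL$ has degree zero and is trivial on it.

A component on which $\cA$ is trivial meets one on which $\cL$ is trivial in a finite set, because $\cA\otimes\cL$ is ample. By connectedness, the same bundle is trivial on all components. But both bundles have positive degree on $Y$.
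\end{proof}

\subsection{The case $\beta=1$}

\begin{prop}\label{prop-beta1}
If $\beta=1$, then $d=4$.
\end{prop}

\begin{proof}
Suppose $n\ge3$. The bundles $\cA|_D$ and $\cL|_D$ are globally generated of degree one, and their product is $\cO_D(1)$.

If $D$ is singular, it is a cone over a connected quadric. One of the two bundles then has degree zero on every ruling of the cone. The morphism which it defines contracts $D$ to a point, and this contradicts its having degree one. If $D$ is smooth of dimension $\ge3$, then $\Pic D$ is generated by $\cO_D(1)$, which is again impossible. Thus $n=3$, $D\cong\PP^1\times\PP^1$, and the two bundles are $\cO(1,0)$ and $\cO(0,1)$. We obtain
\[
(\cA^3)=0,\qquad(\cA^2\cdot\cL)=1,\qquad(\cA\cdot\cL^2)=0.
\]

On a component with $(\cL^3)>0$, the Hodge inequality gives $(\cA^2\cdot\cL)=0$. So $\cA$ is trivial and $\cL$ is ample there. On a component with $(\cL^3)=0$, we have $(\cL^2\cdot\cH)=0$, so the morphism defined by $\cL$ has image of dimension $\le1$. Components of different kinds therefore meet in dimension $\le1$. By connectedness, and since $\cA$ has positive degree, all components are of the second kind. Hence $c+1=(\cH^3)=3$.

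Now $\dim W_0=2$ and $\dim G_1'=6$. The sequence $0\to\cO_Y\to\cA\to\cA|_D\to0$ gives $\dim F\le3$. By \eqref{eq-span}, there are maps $\varphi_1,\varphi_2,\varphi_3:\omega'\to R'$ and elements $w_1,w_2\in\omega'$ such that the six elements $\varphi_i(w_j)$ generate $\fm'$. Since $\omega'$ has rank one, the $2\times2$ minors of the matrix $(\varphi_i(w_j))$ vanish. So $R'$ is a quotient of the completed cone $S$ over the Segre variety $\PP^1\times\PP^2$. As $S$ is a domain of dimension four, $R'\cong S$.

By the Hilbert-Burch theorem, $J$ is generated by the maximal minors of a $2\times3$ matrix. Modulo $x$ this is a Hilbert-Burch matrix of $S$, whose entries generate the maximal ideal of $Q/xQ$. So the entries together with $x$ are coordinates of $Q$, and $R\cong S[[x]]$.

Write $S$ as the completion of the part of $k[a_1,a_2,b_1,b_2,b_3]$ of bidegrees $(i,i)$. Let $S_j$ be the completion of the part of bidegrees $(i+j,i)$. The K\"unneth formula shows that $S_2$ is a CM $S$-module. It has rank one and dual $S_{-2}$. Hence its trace $S_2S_{-2}$ lies in the square of the maximal ideal. By \eqref{eq-trace}, this contradicts Corollary \ref{cor-trace} for $L=S_2[[x]]$.
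\end{proof}

\subsection{The case $\beta=0$}

In this case $\cA|_D$ is globally generated of degree zero, so it is trivial. The sequence $0\to\cO_Y\to\cA\to\cO_D\to0$ shows that $\dim F\le2$. Since $\cA$ is nontrivial and globally generated,
\begin{equation}\label{eq-pencil}
\dim F=2.
\end{equation}
We get a morphism $\pi:Y\to\PP^1$ with $\cA=\pi^*\cO(1)$, whose general fibers are the quadrics $D$.

\begin{prop}\label{prop-beta0}
If $\beta=0$, then $d=4$.
\end{prop}

\begin{proof}
Suppose $n\ge3$. We first determine the shape of $Y$.

\begin{claim}\label{claim-double}
Over a dense open subset of $\PP^1$, the scheme $Y$ is twice a relative hyperplane in a $\PP^n$-bundle $\PP(\cE)$, and $\cH$ is the restriction of $\cO_{\PP(\cE)}(1)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-double}]
Regard $\PP^1$ as the set of lines in $F$. Let $\cE'$ be the cokernel of the map $W_0\otimes\cO(-1)\to G_1'\otimes\cO$ which is $\varphi$ at the point $[\varphi]$. Since $\varphi(W_0)$ vanishes on the fiber over $[\varphi]$, we have a closed embedding $Y\subset\PP(\cE')$. Write
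\[
\cE:=\cE'/\mathrm{torsion}=\bigoplus_{i=0}^n\cO(a_i),\qquad a_0\ge\dots\ge a_n,\qquad a:=\sum a_i.
\]
This bundle is globally generated. A surjection $\cE\to\cO$ would give a nonzero linear function on $G_1'$ vanishing on $F\cdot W_0$, against \eqref{eq-span}. So $a_n\ge1$.

Take a dense open subset of $\PP^1$ over which $\cE'=\cE$ and $Y$ is a flat family of quadrics. Let $Y_0\subset Y$ be the scheme-theoretic closure of the part of $Y$ over it. Then $Y_0$ is a divisor in $\PP(\cE)$, defined by a section of $\mathrm{Sym}^2\cE\otimes\cO(b)$ for some integer $b$. By adjunction and by Lemma \ref{lem-bundles},
\[
\omega_{Y_0}=\cH^{1-n}\otimes\pi^*\cO(a+b-2),\qquad\omega_Y=\cH^{1-n}\otimes\pi^*\cO(-1).
\]
The composite $\omega_{Y_0}=\mathcal{H}om(\cO_{Y_0},\omega_Y)\to\omega_Y\to\omega_Y|_{Y_0}$ is an isomorphism near a general fiber. So $\pi^*\cO(1-a-b)$ has a nonzero section on $Y_0$. Since $\pi_*\cO_{Y_0}=\cO_{\PP^1}$, we get $b\le1-a$.

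Let $z_0,\dots,z_n$ be the fiber coordinates of $\PP(\cE)$. In the equation of $Y_0$, the coefficient of $z_iz_j$ has degree $a_i+a_j+b$. For $(i,j)\ne(0,0)$, this is at most
\[
a_0+a_1+1-a=1-(a_2+\dots+a_n)\le2-n<0.
\]
Only the term $z_0^2$ remains, and the claim follows.
\end{proof}

Let $\ell$ be a line in a general fiber of $\pi$. By the claim, $Y$ is a local complete intersection near $\ell$, and $\Omega_Y|_\ell=\Omega_{\PP(\cE)}|_\ell$. The latter is a vector bundle of rank $n+1$ and degree $-(n+1)$.

Since $x$ is a nonzerodivisor on $G$, the sheaf $\cI\otimes\cO_{\PP'}$ is the ideal of $Y$ in $\PP'$. So $\cI|_\ell$ is a vector bundle of rank $c$. The conormal sequence of $Y$ gives an exact sequence of vector bundles
\[
0\to\cK\to\cI|_\ell\to\Omega_{\PP'}|_\ell\to\Omega_Y|_\ell\to0,
\]
in which $\cK$ has rank one. By adjunction,
\[
\deg\cK=\deg\Omega_Y|_\ell-\deg\omega_Y|_\ell=-(n+1)-(1-n)=-2.
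\]
Hence $\gamma:\cK\to\cO_\ell(1)$ vanishes at some point $p\in\ell$.

The scheme $Y$ is singular at $p$. By our choice of $x$, so is $Z$. Thus $\delta$ is not injective on the $c$-dimensional space $\cI\otimes k(p)$. Its kernel is contained in the line $\cK\otimes k(p)$, so it equals that line. This line is then killed by both $\delta$ and $\gamma$, which contradicts Proposition \ref{prop-jet}.
\end{proof}

\begin{thm}\label{thm-five}
If $R$ has few CM modules and $d\ge5$, then $R$ is a hypersurface.
\end{thm}

\begin{proof}
Otherwise $c\ge2$. Lemma \ref{lem-beta2} and Propositions \ref{prop-beta1} and \ref{prop-beta0} then exclude every value of $\beta$.
\end{proof}

\section{Dimension four}\label{sec-four}

In this section we suppose that $R$ is of finite CM type. We need the following results of Auslander; see \cite[Chapters 2--4]{Yos} or \cite[Chapters 7 and 13]{LW}. The punctured spectrum $U$ of $R$ is regular, so CM modules are locally free on it. Moreover, the Auslander-Reiten translation $\tau$ is a bijection from the indecomposable CM modules other than $R$ onto those other than $\omega$. It is given by $\tau L=\Hom_R(L',\omega)$, where $L'$ is the nonfree part of the $d$-th syzygy of the Auslander transpose of $L$.

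\begin{lem}\label{lem-torsion}
If $d$ is even, then $\omega|_U$ has finite order in $\Pic U$.
\end{lem}

\begin{proof}
Write $\Pic U$ additively. Let $[L]$ be the determinant of $L|_U$ and put $\kappa:=[\omega]$. The transpose of $L$ has determinant $-[L]$. As $d$ is even, $[L']=-[L]$ too. Hence
\[
[\tau L]=[L]+(\rank\tau L)\,\kappa.
\]
Sum this over the nonfree indecomposable $L$. Let $\Sigma$ be the sum of the determinants, and $\rho>0$ the sum of the ranks, of all indecomposable CM modules. We get $\Sigma-\kappa=\Sigma+(\rho-1)\kappa$, that is, $\rho\kappa=0$.
\end{proof}

\begin{lem}\label{lem-sections}
Let $S$ be a local ring of depth $\ge2$. A nontrivial line bundle of finite order on its punctured spectrum cannot be generated by fewer than $\dim S$ sections.
\end{lem}

\begin{proof}
Suitable powers of generating sections are elements of $S$ without common zero on the punctured spectrum. None of them is a unit, because the bundle is nontrivial. Now apply Krull's height theorem.
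\end{proof}

\begin{thm}\label{thm-finite}
If $R$ is of finite CM type and $d\ge4$, then $R$ is a hypersurface.
\end{thm}

\begin{proof}
By Theorem \ref{thm-five}, we may assume $d=4$. Suppose $c\ge2$, and use the notation of Section \ref{subsec-quadrics}. Then $n=2$ and $D$ is a conic. By Lemma \ref{lem-torsion}, the modules $\omega$ and $\omega'$ define line bundles of finite order on the punctured spectra of $R$ and $R'$. These bundles are nontrivial, since the modules have depth $\ge2$ and are not free. By Lemma \ref{lem-beta2}, $\beta$ is $0$ or $1$.

Suppose $\beta=0$. By \eqref{eq-span} and \eqref{eq-pencil}, there are two maps $\omega'\to R'$ whose images generate $\fm'$. They generate the dual of $\omega'$ on the punctured spectrum of the three-dimensional ring $R'$. This contradicts Lemma \ref{lem-sections}.

Suppose $\beta=1$. The degree of a line bundle on a double line is even, so $D$ is smooth or a pair of lines. Let $\mathcal{B}$ be $\cA|_D$ or $\cL|_D$. It is globally generated of degree one. For both kinds of conic, we find $H^0(\mathcal{B}(-1))=H^1(\mathcal{B}(-1))=0$. Hence the module $\bigoplus_jH^0(\mathcal{B}(j))$ is generated by its part of degree zero, which has dimension two.

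As $G'$ and $W$ are CM of dimension three, $H^1(Y,\cO_Y(j))=H^1(Y,\cL(j))=0$ for all $j$. The sequence $0\to\cO_Y\to\cA\to\cA|_D\to0$ now shows that
\[
\Hom_{G'}(W,G')=\bigoplus_jH^0(Y,\cA(j-1))
\]
is generated by three elements.

The image of $W_0$ in $H^0(\cL|_D)$ generates a nontrivial bundle, so it is the whole two-dimensional space. Therefore $H^0(Y,\cL(j))\to H^0(D,\cL(j))$ is surjective for all $j$. It follows that $H^1(Y,\cL\otimes\cA^{-1}(j))=0$ for all $j$. By Serre duality, $H^1(Y,\cA(j))=0$ for all $j$. Since $\cL$ is invertible and $G'$ has depth $\ge2$, the module $\Ext^1_{G'}(W,G')$ embeds into the sum of these groups. So it is zero.

Lift a graded free resolution of $W$ to a filtered free resolution of $\omega'$, and apply $\Hom_{R'}(-,R')$. The result is a complete filtered complex whose associated graded complex has $H^1=0$. Hence
\[
\Ext^1_{R'}(\omega',R')=0\quad\text{and}\quad\gr\Hom_{R'}(\omega',R')=\Hom_{G'}(W,G').
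\]
In particular, $\Hom_{R'}(\omega',R')$ is generated by three elements.

Finally, $\Ext^1_R(\omega,R/xR)=\Ext^1_{R'}(\omega',R')=0$. By Nakayama's lemma, $\Ext^1_R(\omega,R)=0$. So $\Hom_R(\omega,R)\otimes_RR'=\Hom_{R'}(\omega',R')$, and $\Hom_R(\omega,R)$ is generated by three elements. As $d=4$, this contradicts Lemma \ref{lem-sections}.
\end{proof}

\begin{cor}\label{cor-excellent}
Let $R$ be an excellent CM local ring which contains a field and has perfect residue field. If $R$ is of finite CM type and $\dim R\ge4$, then its completion is a hypersurface.
\end{cor}

\begin{proof}
Finite CM type ascends from an excellent CM local ring to its completion \cite[Chapter 10]{LW}. So we may assume that $R$ is complete, with coefficient field $k_0$. Let $k$ be an algebraic closure of $k_0$. The ring $R\otimes_{k_0}k$ is the strict henselization of $R$, and it is excellent.

A CM module over this ring is extended from a CM module $N$ over $R\otimes_{k_0}k_1$, for some finite extension $k_1/k_0$. By separability, $N$ is a direct summand of $N\otimes_{k_0}k_1$. So if $M$ is the sum of the indecomposable CM $R$-modules, then every CM module over $R\otimes_{k_0}k$ lies in $\add(M\otimes_{k_0}k)$. Thus $R\otimes_{k_0}k$ is of finite CM type, and so is its completion. These changes of rings preserve dimension and embedding dimension. The corollary now follows from Theorem \ref{thm-finite}.
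\end{proof}

Lemma \ref{lem-torsion} sums over all indecomposable modules, so it gives nothing for countable type. We therefore leave open:

\begin{prob}
Does Theorem \ref{thm-five} hold for $d=4$?
\end{prob}

\end{document}
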